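\documentclass[oneside,a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,bottom=2cm,left=2cm,right=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\re}{Re}

\title{Potential kernel and most visited sites of planar walks and Lorentz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

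\begin{abstract}
We prove the Erd\H{o}s--Taylor law for every recurrent, genuinely two-dimensional random walk, with no
assumption of symmetry or integrability. Almost surely, the most visited site receives
$(1+o(1))G(n)\log n$ visits before time $n$, where $G(n)$ is the mean number of visits to the origin.
We also count the thick points. The proof rests on an estimate of the potential kernel which holds for
all these walks. By inducing, we extend the law to $\Z^2$-extensions of Young towers. In the periodic
Lorentz gas, the number of collisions in the most visited cell is asymptotic to an explicit multiple of
$(\log n)^2$ in finite horizon, and of $\log n\,\log\log n$ in infinite horizon.
\end{abstract}

\maketitle

\section*{Introduction}

In its first $n$ steps, the simple random walk on $\Z^2$ visits the origin about $\log n$ times, but it
visits some exceptional sites much more often. Erd\H{o}s and Taylor~\cite{ET} showed that the largest
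occupation time lies asymptotically between $(\log n)^2/(4\pi)$ and $(\log n)^2/\pi$, and conjectured that
the upper bound is correct. Dembo, Peres, Rosen and Zeitouni~\cite{DPRZ} proved this conjecture. They also
counted the \emph{thick points}, whose occupation time is a given fraction of the maximum. Their argument
goes through Brownian motion, and covers centred walks with moments of all orders. They asked whether a
finite variance is enough.

\smallskip

This question has been answered for symmetric walks. Bass and Rosen~\cite{BR} needed a moment of order
larger than three, and Jego~\cite{J1} only a finite variance. Jego's proof uses an isomorphism with the
Gaussian free field, hence reversibility. Much finer results exist for the simple random walk and for Brownian
motion, on thick points~\cite{J2} and on the related cover times~\cite{DRZ,Zhou}. To our knowledge, the
question has remained open for non-symmetric walks with finite variance, and no law of this type is known
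for recurrent planar walks with infinite variance. Nor is one known for the periodic Lorentz gas, although
the visits to a fixed cell are well understood~\cite{DSV,PT}. Infinite variance arises naturally in this
model, as soon as there are open corridors between the obstacles.

\smallskip

In this article we remove both the symmetry and the moment assumptions. Theorem~\ref{thm:walk} gives the
largest occupation time and the number of thick points for every recurrent planar walk, in terms of its
truncated Green function. Theorem~\ref{thm:ext} gives the same conclusion for a class of deterministic
systems, which contains Lorentz gases with finite or infinite horizon.

\smallskip

Our starting point is the work of P\`ene and Thomine~\cite{PT}. They read off from the potential kernel
both the probability that an excursion hits a site and the exponential law of the number of visits to that
site, and they carry such information between a system and its induced maps. They work at the scale of
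convergence in distribution, with steps in the domain of attraction of a stable law. We follow the same plan
for events of probability $n^{-a}$. This requires two more ingredients. The first is an estimate of the
potential kernel which assumes nothing on the tails (Theorem~\ref{thm:kernel}). The second is a truncated
second moment argument which uses no information on the walk besides this estimate. The principle of a
truncation at many scales is borrowed from~\cite{DPRZ} and~\cite{BDG}.

\smallskip

Section~\ref{sec:main} contains the statements. In Section~\ref{sec:walk} we deduce
Theorem~\ref{thm:walk} from Theorem~\ref{thm:kernel}, which is proved independently in
Section~\ref{sec:kernel}. Section~\ref{sec:ext} deals with $\Z^2$-extensions, and
Section~\ref{sec:app} with billiards.

\section{Main results}\label{sec:main}

\subsection{Setting and goals}

Let $(S_k)_{k\geq0}$ be a process with values in $\Z^2$ and $S_0=0$. We set
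\[
\ell_n(x):=\#\{0\leq k<n:\ S_k=x\},\qquad G(t):=\sum_{0\leq k<t}\Pb(S_k=0),
\]
and, for $a>0$,
\[
M_n(a):=\#\{x\in\Z^2:\ \ell_n(x)\geq a\,G(n)\log n\}.
\]

\begin{definition}[Erd\H{o}s--Taylor law]
The process satisfies the Erd\H{o}s--Taylor law if, almost surely,
\[
\lim_{n\to\infty}\frac{\max_x\ell_n(x)}{G(n)\log n}=1
\qquad\text{and}\qquad
\lim_{n\to\infty}\frac{\log M_n(a)}{\log n}=1-a\quad\text{for all }a\in(0,1).
\]
\end{definition}

A random walk with step $X$ is \emph{planar} if the support of $X$ generates a subgroup of rank two.
Identifying this subgroup with $\Z^2$ changes neither $G$ nor the list of occupation times. We have two goals:
\begin{itemize}
\item[(A)] to prove the Erd\H{o}s--Taylor law for all recurrent planar walks;
\item[(B)] to prove it when $S_k$ is a Birkhoff sum over a hyperbolic dynamical system.
\end{itemize}

\subsection{Most visited sites of random walks}

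\begin{theorem}\label{thm:walk}
Every recurrent planar random walk satisfies the Erd\H{o}s--Taylor law.
\end{theorem}

A centred planar walk with finite variance is recurrent, and its function $G$ can be computed from
Equation~\eqref{eq:G} below. This answers the question of~\cite{DPRZ}.

\begin{corollary}
Assume that $X$ is centred, has a finite covariance matrix $\Sigma$, and generates $\Z^2$. Then the
Erd\H{o}s--Taylor law holds with $G(n)\sim\log n/(2\pi\sqrt{\det\Sigma})$.
\end{corollary}

\begin{remark}[Dimension one]
Planarity cannot be dropped. For the simple random walk on $\Z$, both $G(n)$ and $\max_x\ell_n(x)$ are
of order $\sqrt n$.
\end{remark}

\subsection{Potential kernel and hitting probabilities}

Let $\T:=[-\pi,\pi]^2$ and $\psi(\theta):=1-\E[e^{i\theta\cdot X}]$. For $n\geq1$, put
\[
g_n(x):=\sum_{k\geq0}\Big(\frac n{n+1}\Big)^k\,\Pb(S_k=x).
\]
As in~\cite{PT}, let $\alpha(x)^{-1}$ be the probability that an excursion from $0$ hits $x$.

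\begin{theorem}\label{thm:kernel}
Consider a recurrent random walk whose step generates $\Z^2$. There is a concave, non-decreasing and Lipschitz
function $\gamma:[0,\infty)\to(0,\infty)$ such that, uniformly in $t\geq1$, $n\geq1$ and $x\in\Z^2$,
\begin{align}
G(t)&=\frac1{4\pi^2}\int_{\T\cap\{|\theta|>t^{-1/2}\}}\frac{\dd\theta}{|\psi(\theta)|}+O(1)
=\gamma(\log t)+O(1),\label{eq:G}\\
g_n(x)&=G(n)-G\big(\min\{|x|^2,n\}\big)+O\big(\sqrt{G(n)}\big),\label{eq:profile}\\
\alpha(x)&=2G(|x|^2)+O(1)\qquad(x\neq0).\label{eq:alpha}
\end{align}
\end{theorem}

Thus the potential kernel is radial at first order, however skewed or anisotropic the step may be.
Equation~\eqref{eq:alpha} is not needed below. For random walks, it removes the regular variation
assumption from the planar estimate of~\cite{PT}.

\subsection{$\Z^2$-extensions}

Let $(A,\mu,T)$ be a probability-preserving system, let $F:A\to\Z^2$ be measurable, and put
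$S_k:=\sum_{i<k}F\circ T^i$, seen as a process on $(A,\mu)$. We assume that this process is modelled by a
Young tower with exponential tails, in the following sense.

\begin{hypothesis}\label{hyp}
There are a countable alphabet $\mathcal B$, a shift-invariant probability measure $m$ on $\mathcal B^\N$, and
for each $b\in\mathcal B$ a word $w(b)$ of $r(b)\geq1$ elements of $\Z^2$, with the following properties.
\begin{itemize}
\item[(i)] For each $b$, the shift sends the restriction of $m$ to the cylinder $[b]$ to a measure $J_b\,m$
with $J_b>0$. The functions $\log J_b$ are uniformly Lipschitz for the distance
$\beta^{\inf\{k:\,\omega_k\neq\omega'_k\}}$, for some $\beta\in(0,1)$.
\item[(ii)] $\sum_bm[b]e^{tr(b)}<\infty$ for some $t>0$.
\item[(iii)] Choose $(\omega,j)$ in $\{0\leq j<r(\omega_0)\}$ according to the normalized product of $m$ and
the counting measure. Deleting the first $j$ terms of $w(\omega_0)w(\omega_1)\cdots$ yields a sequence with
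the law of $(F\circ T^k)_{k\geq0}$.
\end{itemize}
\end{hypothesis}

The case $r\equiv1$ is that of Markov extensions of Gibbs--Markov maps with full branches. No
integrability of $F$ is required.

\begin{theorem}\label{thm:ext}
Assume Hypothesis~\ref{hyp}. Assume that $G(n)\to\infty$, and that the map $(y,p)\mapsto(Ty,p+F(y))$ is ergodic
on $A\times\Z^2/H$ for every subgroup $H$ of finite index. Then $(S_k)$ satisfies the Erd\H{o}s--Taylor law.
\end{theorem}

The last two assumptions hold whenever the $\Z^2$-extension is conservative and ergodic.

\subsection{Application to periodic Lorentz gases}

Take finitely many convex obstacles in the plane, together with their translates by $\Z^2$. We assume that
all these sets have disjoint closures and $\mathcal C^3$ boundaries of positive curvature. The \emph{cell}
$p\in\Z^2$ is the union of the translates by $p$. A particle starts from the cell $0$, moves in straight
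lines and is reflected elastically. Let $S_k$ be the cell of its $k$th collision. We consider two cases.
\begin{itemize}
\item \emph{Finite horizon}: every line meets the interior of an obstacle. Then $S_n/\sqrt n$ converges in
distribution to a non-degenerate Gaussian vector (see~\cite{Young,SV1}).
\item \emph{Infinite horizon}: two non-parallel strips of positive width avoid all obstacles. Then
$S_n/\sqrt{n\log n}$ converges in distribution to a non-degenerate Gaussian vector~\cite{SV2}.
\end{itemize}
In both cases we write $\Sigma$ for the covariance matrix of the limit.

\begin{corollary}\label{cor:lorentz}
The Lorentz gas satisfies the Erd\H{o}s--Taylor law. In particular, for almost every initial position and
velocity,
\[
\max_{p\in\Z^2}\ell_n(p)\sim\frac1{2\pi\sqrt{\det\Sigma}}\times
\begin{cases}(\log n)^2&\text{in finite horizon,}\\ \log n\,\log\log n&\text{in infinite horizon.}\end{cases}
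\]
\end{corollary}

\section{Theorem~\ref{thm:walk}: strategy and proof}\label{sec:walk}

In this section the step generates $\Z^2$, and we take Theorem~\ref{thm:kernel} for granted.

\subsection{Strategy of the proof}

We kill the walk at a geometric time of mean about $n$. The number of visits to a site which is hit is then
geometric, with mean about $G(n)$. Hence the expected number of thick points is $n^{1-a+o(1)}$, which gives the
upper bounds.

\smallskip

The plain second moment can be too large, because two nearby sites tend to be thick together when their whole
neighbourhood is visited too often. We therefore discard the sites for which this happens at some scale. One
usually measures it by counting crossings of annuli, but our walk may jump over any annulus. We use instead the
average occupation time of the annulus. Every event of interest then concerns a few linear combinations of
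occupation times, and its probability can be bounded with the potential kernel alone.

\smallskip

For two sites $x$ and $y$ we use the observable $\one_x+(\one_y-h)$, where $h$ is the uniform probability on an
annulus around $x$. The term in parentheses has zero sum, like the observables of~\cite{PT}, and its potential
is negligible far from $x$. The concavity of $\gamma$ ensures that the resulting bound compensates for the number of
pairs at each scale. This yields thick points with probability $n^{-\eps}$, and independent repetitions finish
the proof.

\subsection{The killed walk}

Let $\zeta\geq1$ be independent of the walk, with $\Pb(\zeta>k)=(n/(n+1))^k$. Put
\[
\ell(x):=\#\{k<\zeta:\ S_k=x\},\qquad g:=g_n(0),\qquad K^x(z):=g_n(x-z)/g.
\]
The number $K^x(z)$ is the probability that the killed walk started from $z$ hits $x$. We have
\begin{equation}\label{eq:geom}
\Pb(\ell(x)\geq k)=K^x(0)\,(1-1/g)^{k-1}\quad(k\geq1),\qquad\sum_xK^x(z)=\frac{n+1}g.
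\end{equation}
By Theorem~\ref{thm:kernel} and recurrence, $g\sim G(n)\sim\gamma(\log n)$, $g\to\infty$ and $g=O(\log n)$.

\smallskip

Our basic tool is the following Feynman--Kac bound. We write $\Pb_z$ and $\E_z$ for the walk started from $z$.

\begin{lemma}\label{lem:FK}
Let $c$ and $V$ be finitely supported real functions on $\Z^2$, and let $u:=\sum_wc(w)K^w$. Let $\eta>0$ be such
that $u+\eta>0$ and $V\leq c/(u+\eta)$ everywhere. Then, for all $z$,
\[
\E_z\Big[\exp\Big(\frac1g\sum_wV(w)\ell(w)\Big)\Big]\leq1+\frac{u(z)}\eta.
\]
\end{lemma}

Fix $\delta\in(0,1/10)$ such that $1/\delta$ is an integer, and let $J:=\delta^{-2}$. For $1\leq j\leq J$, set
\[
r_j:=n^{j/(2J)},\qquad\rho_j:=1-\frac{\gamma(\frac jJ\log n)}{\gamma(\log n)}.
\]
Let $h_j^x$ be the uniform probability on $\{w\in\Z^2:\ r_j/2<|w-x|\leq r_j\}$, and put
\[
\bar\ell_j(x):=\sum_wh_j^x(w)\ell(w),\qquad\bar K_j^x:=\sum_wh_j^x(w)K^w.
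\]

\begin{lemma}\label{lem:annuli}
There is a sequence $\eps_n\to0$, with $\eps_n\geq1/\log n$, such that for all $j$, $x$ and $z$:
\begin{itemize}
\item[(a)] $K^x(z)\leq\rho_j+\eps_n$ if $|z-x|>r_j/2$, and $K^x(z)\geq\rho_j-\eps_n$ if $|z-x|\leq2r_j$;
\item[(b)] $\bar K_j^x(z)\leq\min\{\rho_j,K^x(z)\}+\eps_n$, and $\bar K_j^x(z)\geq\rho_j-\eps_n$ if $|z-x|\leq r_j$;
\item[(c)] $0\leq\rho_j\leq1-j/J$, and $\rho_{j-1}-\rho_j\leq1/j$ if $j\geq2$.
\end{itemize}
\end{lemma}

Both lemmas are proved in Subsection~\ref{subsec:technical}.

\subsection{Proof of Theorem~\ref{thm:walk}}\label{subsec:proof}

Let $a>0$ and $N:=\lceil ag\log n\rceil$. All asymptotics are taken as $n\to\infty$, with $a$ and $\delta$ fixed.

\medskip
\noindent\textbf{Step 1: upper bounds.}
Since $g\to\infty$, Equation~\eqref{eq:geom} gives
\begin{equation}\label{eq:first}
\sum_x\Pb(\ell(x)\geq N)=n^{1-a+o(1)}.
\end{equation}
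The event $\{\zeta\geq n\}$ is independent of the walk and has probability at least $1/e$. On this event
$\ell\geq\ell_n$. Hence $\E[M_n(a)]\leq n^{1-a+o(1)}$ for every $a>0$. We apply Markov's inequality and the
Borel--Cantelli lemma along the powers of $2$. Since $\ell_n$ increases with $n$ and
$G(2n)\log(2n)\sim G(n)\log n$, we get almost surely
\[
M_n(a)\leq n^{1-a+o(1)}\qquad\text{for all }a>0.
\]
For $a>1$, this means that $M_n(a)=0$ for large $n$.

\medskip
\noindent\textbf{Step 2: the truncated first moment.}
From now on $a<1$. Call $x$ \emph{good} if
\[
\ell(x)\geq N\qquad\text{and}\qquad\bar\ell_j(x)\leq(\rho_j+\delta)^2N\quad\text{for all }1\leq j\leq J.
\]
Let $\mathcal N$ be the number of good sites. We claim that
\begin{equation}\label{eq:EN}
\E[\mathcal N]=n^{1-a+o(1)}.
\end{equation}
Fix $j$ and $x$. Take $c=\one_x+\delta h_j^x$, so that $u=K^x+\delta\bar K_j^x$, and take $\eta=\eps_n$. By
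Lemma~\ref{lem:annuli}, $u+\eta$ is at most $1+\delta\rho_j+2\eps_n$ at $x$, and at most
$(1+\delta)(\rho_j+2\eps_n)$ on the support of $h_j^x$. So Lemma~\ref{lem:FK} applies to
\[
V:=\frac{\one_x}{1+\delta\rho_j+2\eps_n}+\frac{\delta\,h_j^x}{(1+\delta)(\rho_j+2\eps_n)}\geq0.
\]
Suppose that $\ell(x)\geq N$ and $\bar\ell_j(x)>(\rho_j+\delta)^2N$. Using $p^2/q\geq2p-q$ with $p=\rho_j+\delta$ and
$q=\rho_j+2\eps_n$, we find for large $n$
\[
\frac1N\sum_wV(w)\ell(w)\geq1-\delta\rho_j-2\eps_n+\delta(1-\delta)(\rho_j+2\delta-2\eps_n)\geq1+\frac{\delta^2}2.
\]
Markov's inequality, applied to the non-negative variable $\exp(\sum V\ell/g)-1$, yields
\[
\Pb\big(\ell(x)\geq N,\ \bar\ell_j(x)>(\rho_j+\delta)^2N\big)
\leq\frac{K^x(0)+\delta\bar K_j^x(0)}{\eps_n\,\big(n^{a(1+\delta^2/2)}-1\big)}.
\]
By~\eqref{eq:geom}, the sum of the right-hand side over $x$ and $j$ is at most $n^{1-a-a\delta^2/2+o(1)}$. This is
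negligible compared with~\eqref{eq:first}, which proves~\eqref{eq:EN}.

\medskip
\noindent\textbf{Step 3: the second moment.}
We claim that
\begin{equation}\label{eq:EN2}
\E[\mathcal N^2]\leq n^{2(1-a)+8\delta+o(1)}.
\end{equation}
We sum the probability that $x$ and $y$ are both good over three kinds of pairs.

\smallskip
\emph{Close pairs}: $|x-y|\leq r_{1/\delta}=n^{\delta/2}$. They contribute $O(n^\delta\,\E[\mathcal N])$.

\smallskip
\emph{Intermediate pairs}: $r_{j-1}<|x-y|\leq r_j$, with $1/\delta<j\leq J$. Take $c=\one_x+\one_y-h_j^x$ and
$\eta=\delta$, so that $u=K^x+K^y-\bar K_j^x\leq2$. By Lemma~\ref{lem:annuli}(b) we have $u\geq K^y-\eps_n$.
For large $n$, the function $u+\eta$ is therefore positive. By Lemma~\ref{lem:annuli}(a), it is at least
$\rho_j+\delta/2$ on the support of $h_j^x$. At $x$ and at $y$,
\[
u+\eta\leq1+(\rho_{j-1}+\eps_n)-(\rho_j-\eps_n)+\delta\leq1+3\delta,
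\]
by Lemma~\ref{lem:annuli}(c). So Lemma~\ref{lem:FK} applies to
\[
V:=\frac{\one_x+\one_y}{1+3\delta}-\frac{h_j^x}{\rho_j+\delta/2}.
\]
Note that $(\rho_j+\delta)^2\leq(\rho_j+2\delta)(\rho_j+\delta/2)$. Hence, on the event
\[
E:=\big\{\ell(x)\geq N,\ \ell(y)\geq N,\ \bar\ell_j(x)\leq(\rho_j+\delta)^2N\big\},
\]
we have $\sum V\ell\geq(2-\rho_j-8\delta)N$. It follows that, for every $z$,
\[
\Pb_z(E)\leq(1+2/\delta)\,n^{-a(2-\rho_j-8\delta)}\leq(1+2/\delta)\,n^{-a(1+j/J)+8\delta}.
\]
If $x$ and $y$ are good, then the walk hits $\{x,y\}$, and the path which starts at this hitting time satisfies
$E$. By the strong Markov property, the probability that both sites are good is at most
$(K^x(0)+K^y(0))\sup_z\Pb_z(E)$. By~\eqref{eq:geom}, the sum of $K^x(0)+K^y(0)$ over the pairs at distance at most
$r_j$ is $O(n^{1+j/J})$. These pairs thus contribute
\[
O\big(n^{(1-a)(1+j/J)+8\delta}\big)=O\big(n^{2(1-a)+8\delta}\big).
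\]

\smallskip
\emph{Distant pairs}: $|x-y|>r_J=\sqrt n$. Now $K^x(y)$ and $K^y(x)$ are at most $\eps_n$. Lemma~\ref{lem:FK},
with $c=\one_x+\one_y$, $\eta=\delta$ and $V=c/(1+2\delta)$, gives for all real $t$
\[
\Pb_y\big(\ell(x)+\ell(y)\geq t\big)\leq(1+2/\delta)\,e^{-t/((1+2\delta)g)}.
\]
Up to exchanging the two sites, $x$ is hit first. The probability that the killed walk hits $y$ for the first time
after exactly $k\geq1$ visits to $x$ is at most $K^x(0)(1-1/g)^{k-1}K^y(x)$. Therefore the probability that $x$ is
hit first and that both sites are good is at most
\[
K^x(0)K^y(x)\sum_{k\geq1}e^{-(k-1)/g}\,(1+2/\delta)\,e^{-(2N-k)/((1+2\delta)g)}
\leq K^x(0)K^y(x)\,n^{-2a+4\delta+o(1)}.
\]
By~\eqref{eq:geom}, these pairs contribute at most $n^{2(1-a)+4\delta+o(1)}$. This proves~\eqref{eq:EN2}.

\medskip
\noindent\textbf{Step 4: lower bounds.}
By the Paley--Zygmund inequality, $\Pb(\mathcal N\geq\E[\mathcal N]/2)\geq n^{-8\delta+o(1)}$. The probability that
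$\zeta>n^{1+\delta}$ decays faster than any power of $n$. Hence, for large $n$, a piece of the walk with
$\lfloor n^{1+\delta}\rfloor$ steps has probability at least $n^{-9\delta}$ of visiting $n^{1-a-\delta}$ sites or
more, at least $N$ times each.

Consider $\lfloor n^{10\delta}\rfloor$ consecutive pieces. They are independent up to translations, so they all fail
with probability at most $e^{-n^\delta/2}$. By the Borel--Cantelli lemma, almost surely one of them succeeds for
every large $n$.

Given a large time $t$, let $n:=\lfloor t^{1/(1+11\delta)}\rfloor$. By concavity,
$\gamma(\log n)\geq\frac{\log n}{\log t}\gamma(\log t)$, so that $g\log n\geq(1+12\delta)^{-2}G(t)\log t$.
Thus, almost surely,
\[
\liminf_{t\to\infty}\frac{\log M_t\big(a(1+12\delta)^{-2}\big)}{\log t}\geq\frac{1-a-\delta}{1+11\delta}.
\]
Given $a'\in(0,1)$, take $a=(1+12\delta)^2a'$ and let $\delta$ go to $0$. We get
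$M_t(a')\geq t^{1-a'+o(1)}$ almost surely. By monotonicity this holds for all $a'\in(0,1)$ at once. In particular
$\max_x\ell_t(x)\geq(1-o(1))G(t)\log t$. Together with Step 1, this proves the theorem.\qed

\subsection{Technical lemmas}\label{subsec:technical}

\begin{proof}[Proof of Lemma~\ref{lem:FK}]
Send the walk to a cemetery state at time $\zeta$, and call the resulting chain $(\hat S_k)$. Let
$\hat u:=u+\eta$ on $\Z^2$. At the cemetery, put $\hat u:=\eta$ and $V:=0$. Since $gK^w$ is the Green function of
the killed walk, we have for $z\in\Z^2$
\[
\E_z[\hat u(\hat S_1)]=\hat u(z)-\frac{c(z)}g\leq\hat u(z)\exp\Big(-\frac{c(z)}{g\,\hat u(z)}\Big)
\leq\hat u(z)\,e^{-V(z)/g}.
\]
Hence $\hat u(\hat S_k)\exp(\sum_{i<k}V(\hat S_i)/g)$ is a non-negative supermartingale. Its limit is
$\eta\exp(\sum V\ell/g)$, and we conclude with Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:annuli}]
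Let $\rho(r):=1-\gamma(2\log r)/\gamma(\log n)$ for $1\leq r\leq\sqrt n$, and extend $\rho$ by constants on both
sides. Then $\rho$ is non-increasing and $\rho(r_j)=\rho_j$. By Theorem~\ref{thm:kernel}, uniformly in $x$, $z$ and $r$,
\begin{equation}\label{eq:rho}
K^x(z)=\rho(|z-x|)+o(1)\qquad\text{and}\qquad\rho(r/g)-\rho(r)=O\Big(\frac{\log g}g\Big)=o(1).
\end{equation}
This gives (a), and then the lower bound in (b).

Let $r:=\max\{r_j,|z-x|\}$. If $r>2r_j$, every $w$ in the support of $h_j^x$ satisfies $|w-z|\geq r/2$.
Otherwise, the set $\{w:\ |w-z|<r/g\}$ has $h_j^x$-measure $o(1)$. In both cases, \eqref{eq:rho} and $K^w\leq1$
yield $\bar K_j^x(z)\leq\rho(r)+o(1)$. This is the upper bound in (b).

Finally, $\gamma$ is concave, non-decreasing and positive. So the differences $\rho_{j-1}-\rho_j$ are non-negative and
non-increasing in $j$, with $\rho_0:=\rho(1)\leq1$ and $\rho_J=0$. This gives (c).
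\end{proof}

\section{Theorem~\ref{thm:kernel}: proof}\label{sec:kernel}

We compare $1/\psi$ with $1/|\psi|$, and use the behaviour of $|\psi|$ under doubling as a substitute for regular
variation. Put $\nu:=|\psi|^{1/2}$, an even and $2\pi\Z^2$-periodic function. Since the step generates $\Z^2$, there
is $c>0$ such that~\cite[\S7, P5]{Spitzer}
\begin{equation}\label{eq:ell}
\nu(\theta)^2\geq\re\psi(\theta)\geq c|\theta|^2\qquad(\theta\in\T).
\end{equation}
The constants $C$ below depend only on the walk.

\subsection{A doubling inequality}

Expanding the product, we see that
\[
\psi(\theta+\theta')=\psi(\theta)+\psi(\theta')-\E\big[(1-e^{i\theta\cdot X})(1-e^{i\theta'\cdot X})\big].
\]
Moreover $\E|1-e^{i\theta\cdot X}|^2=2\re\psi(\theta)$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:sub}
\nu(\theta+\theta')\leq\nu(\theta)+\nu(\theta')\qquad\text{and}\qquad
|\psi(2\theta)|\leq2|\psi(\theta)|+2\re\psi(\theta).
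\end{equation}
The first inequality is classical for negative definite functions~\cite{BF}. The second one gains something when
$\psi$ is not real, and this will limit the total effect of the asymmetry. Let
\[
D:=\frac1{|\psi|}-\re\frac1\psi\geq0,\qquad A_j:=\{2^{-j-1}<|\theta|\leq2^{-j}\},\qquad
I_j:=\int_{A_j}\frac{\dd\theta}{|\psi(\theta)|}.
\]

\begin{lemma}\label{lem:doubling}
The sequence $(I_j)_{j\geq0}$ is non-increasing, and $D$ is integrable on $\T$.
\end{lemma}

\begin{proof}
For $0<|\theta|\leq1/2$, Equation~\eqref{eq:sub} gives
\[
\frac4{|\psi(2\theta)|}-\frac1{|\psi(\theta)|}
=\frac{4|\psi(\theta)|-|\psi(2\theta)|}{|\psi(\theta)|\,|\psi(2\theta)|}
\geq\frac{2\big(|\psi(\theta)|-\re\psi(\theta)\big)}{4|\psi(\theta)|^2}=\frac{D(\theta)}2.
\]
Integrating over $A_j$, with $j\geq1$, we get $I_{j-1}-I_j\geq\frac12\int_{A_j}D\geq0$. Summing over $j$ gives
$\int_{|\theta|\leq1/2}D\leq2I_0$. On the rest of $\T$, the function $D$ is bounded by~\eqref{eq:ell}.
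\end{proof}

\subsection{An oscillatory integral}

\begin{lemma}\label{lem:osc}
For all $\eps\in(0,1]$ and all $x\in\Z^2$ with $|x|\geq1/\eps$,
\[
\Big|\int_{\T\cap\{|\theta|>\eps\}}\frac{e^{-i\theta\cdot x}}{|\psi(\theta)|}\dd\theta\Big|\leq C.
\]
\end{lemma}

\begin{proof}
For $s>0$, let $f_s:=\max\{\nu,s\}^{-2}$ and $\hat f_s(x):=\int_\T e^{-i\theta\cdot x}f_s(\theta)\dd\theta$.
By~\eqref{eq:ell}, the functions $f_\eps$ and $\one_{\{|\theta|>\eps\}}/|\psi|$ agree on $\T$ outside a disc of radius
$C\eps$, and both are bounded by $C\eps^{-2}$. So it is enough to bound $\hat f_\eps(x)$.

Let $\sigma>0$ be the minimum of $\nu$ on $\{\theta\in\T:\ \cos(\theta\cdot x)\leq0\}$, attained at $\theta_0$.
First let $s\geq\sigma$. By~\eqref{eq:sub}, translation by $\theta_0$ changes $\nu$ by at most $\sigma$, so
\[
|f_s(\theta+\theta_0)-f_s(\theta)|\leq C\sigma\max\{\nu(\theta),s\}^{-3}.
\]
This translation multiplies $\hat f_s(x)$ by $e^{i\theta_0\cdot x}$, and $|e^{i\theta_0\cdot x}-1|\geq\sqrt2$.
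Using~\eqref{eq:ell}, we get
\begin{equation}\label{eq:high}
|\hat f_s(x)|\leq C\sigma\int_{\R^2}\max\{|\theta|,s\}^{-3}\dd\theta\leq C\sigma/s\leq C\qquad(s\geq\sigma).
\end{equation}
This settles the case $\eps\geq\sigma$.

Assume now that $\eps<\sigma$. Let $s\in[\eps,\sigma]$, and let $\theta\in\T$ satisfy $\nu(\theta)<s$. For every integer
$1\leq k\leq\sigma/s$ we have $\nu(k\theta)<\sigma$, and thus $\cos(k\theta\cdot x)>0$. By induction on $k$, the
distance from $\theta\cdot x$ to $2\pi\Z$ is less than $\pi/(2k)$ for all these $k$. It is therefore at most
$\pi s/\sigma$. Moreover $|\theta|\leq Cs$ by~\eqref{eq:ell}.

The set $\T\cap\{\nu<s\}$ is thus contained in a disc of radius $Cs$, and in a family of parallel strips of width
$2\pi s/(\sigma|x|)$ and period $2\pi/|x|$. Since $s|x|\geq1$, at most $Cs|x|$ strips meet the disc. Hence this set has
area at most $Cs^3/\sigma$, and
\[
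\int_\T|f_\eps-f_\sigma|\dd\theta=\int_\eps^\sigma\frac2{s^3}\operatorname{Leb}\big(\T\cap\{\nu<s\}\big)\dd s\leq C.
\]
We conclude by applying~\eqref{eq:high} with $s=\sigma$.
\end{proof}

\subsection{End of the proof}

For $r\geq1$, let
\[
\Gamma(r):=\frac1{4\pi^2}\int_{\T\cap\{|\theta|>1/r\}}\frac{\dd\theta}{|\psi(\theta)|}.
\]
Let $\gamma$ be the piecewise affine function such that $\gamma(k\log4)=\Gamma(2^k)$ for all integers $k\geq0$. By
Lemma~\ref{lem:doubling}, $\gamma$ is concave, non-decreasing and Lipschitz, and $\Gamma(\sqrt t)=\gamma(\log t)+O(1)$.

\smallskip

Fourier inversion gives
\begin{equation}\label{eq:fourier}
\frac n{n+1}\,g_n(x)=\frac1{4\pi^2}\int_\T\frac{e^{-i\theta\cdot x}}{1/n+\psi(\theta)}\dd\theta.
\end{equation}
On $\{|\theta|\leq n^{-1/2}\}$ the integrand is bounded by $n$. Elsewhere, $|(1/n+\psi)^{-1}-\psi^{-1}|$ is at most
$n^{-1}|\psi|^{-2}\leq Cn^{-1}|\theta|^{-4}$. Since $g_n(x)\leq n+1$, we get uniformly in $x$
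\begin{equation}\label{eq:cut}
g_n(x)=\frac1{4\pi^2}\int_{\T\cap\{|\theta|>n^{-1/2}\}}\frac{e^{-i\theta\cdot x}}{\psi(\theta)}\dd\theta+O(1).
\end{equation}
For $x=0$, taking real parts and using Lemma~\ref{lem:doubling}, we find $g_n(0)=\Gamma(\sqrt n)+O(1)$.

\smallskip

Let $X'$ be an independent copy of $X$. The subgroup generated by $X-X'$ has finite index. Otherwise the class of $X$
in the quotient would be a constant of infinite order, and the walk would never return to $0$.
Applying~\eqref{eq:ell} to $X-X'$ on this subgroup gives
$\Pb(S_k=0)\leq(4\pi^2)^{-1}\int_\T|1-\psi|^k\leq C/k$. Hence $G(n)=g_n(0)+O(1)$. This proves~\eqref{eq:G}, as well
as~\eqref{eq:profile} for $x=0$.

\smallskip

Let $x\neq0$. We have $|1/\psi-1/|\psi||^2=2D/|\psi|$. By the Cauchy--Schwarz inequality and
Lemma~\ref{lem:doubling}, replacing $\psi$ with $|\psi|$ in~\eqref{eq:cut} creates an error
$O(\Gamma(\sqrt n)^{1/2})$. If $|x|\geq\sqrt n$, the new integral is bounded by Lemma~\ref{lem:osc}. If
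$|x|<\sqrt n$, the same lemma bounds the contribution of $\{|\theta|>1/|x|\}$. Moreover,
\[
\int_{|\theta|\leq1/|x|}\frac{|e^{-i\theta\cdot x}-1|}{|\psi(\theta)|}\dd\theta
\leq C\int_{|\theta|\leq1/|x|}\frac{|x|}{|\theta|}\dd\theta\leq C.
\]
So the remaining frequencies contribute $\Gamma(\sqrt n)-\Gamma(|x|)+O(1)$. This proves~\eqref{eq:profile}.

\smallskip

Finally, Spitzer's formula~\cite[\S11, P5]{Spitzer} states that $\alpha(x)$ is the symmetrized potential kernel
$\sum_k\big(2\Pb(S_k=0)-\Pb(S_k=x)-\Pb(S_k=-x)\big)$. By Abel summation, \eqref{eq:fourier} and dominated
convergence,
\[
\alpha(x)=\frac1{2\pi^2}\int_\T\big(1-\cos(\theta\cdot x)\big)\re\frac1{\psi(\theta)}\dd\theta.
\]
The disc $\{|\theta|\leq1/|x|\}$ contributes $O(1)$. By Lemmas~\ref{lem:doubling} and~\ref{lem:osc}, its complement
contributes $2\Gamma(|x|)+O(1)$. This proves~\eqref{eq:alpha}.\qed

\section{Theorem~\ref{thm:ext}: context and proof}\label{sec:ext}

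\subsection{Strategy: inducing twice}

We first induce on regeneration times, which gives a true random walk. Its step may be neither symmetric nor square
integrable, so we need Theorem~\ref{thm:walk} in its full generality. We then induce on the returns of this walk to a
site. As in~\cite{PT}, the occupation time becomes a sum over excursions, whose mean is given by Kac's formula.

\subsection{Regeneration}

The next lemma is a form of Korepanov's construction~\cite{Kor}. We recall the short proof.

\begin{lemma}\label{lem:regen}
Under Hypothesis~\ref{hyp}, $m$ is the law of a concatenation of independent and identically distributed non-empty
words on $\mathcal B$, and the sum of $r$ over the letters of such a word has an exponential moment.
\end{lemma}

\begin{proof}
Let $\mathcal C_L$ be the set of probability densities, with respect to $m$, whose logarithm is $L$-Lipschitz. Such
densities take values in $[e^{-L},e^L]$. Let $L_0>0$ be a common Lipschitz constant for the functions $\log J_b$. Choose
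$L$ such that $L':=\beta L+L_0<L$, and let $q>0$ satisfy $(1-qe^{L'})^{-1}\leq L/L'$ and $qe^{L'}<1$.

Suppose that $\omega$ has a density $f\in\mathcal C_L$. Given $\omega_0=b$, its shift has a density $f'$ proportional to
$f(b\,\cdot)J_b$, so $f'\in\mathcal C_{L'}$. By the choice of $q$, we can write $f'=q+(1-q)f''$ with $f''\in\mathcal C_L$.

We may thus draw the letters one at a time, starting from the density $1$. After each letter, with probability $q$ we
end the current word and start again from the density $1$. Otherwise we go on with the density $f''$. The resulting
sequence has law $m$, and the words are independent and identically distributed.

Given the past, the next letter is $b$ with probability at most $e^Lm[b]$. So the conditional expectation of $e^{tr}$ is at
most $\phi(t):=1+e^L\sum_bm[b](e^{tr(b)}-1)$, which tends to $1$ as $t\to0$. The exponential moment of order $t$ of a word is
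at most $\sum_{k\geq1}q(1-q)^{k-1}\phi(t)^k$, and this is finite for small $t>0$.
\end{proof}

Let $\omega$ have law $m$, and let $(Y_k)_{k\geq0}$ be the partial sums of $w(\omega_0)w(\omega_1)\cdots$, with $Y_0=0$.
Lemma~\ref{lem:regen} cuts this path into independent and identically distributed \emph{blocks}. Block $i\geq0$ starts at
time $T_i$ and has length $R_i=T_{i+1}-T_i$. Put
\[
Z_i:=Y_{T_i},\qquad\xi_i(z):=\#\{T_i\leq k<T_{i+1}:\ Y_k-Z_i=z\},\qquad L_n(x):=\sum_{i<n}\xi_i(x-Z_i).
\]
Then $(Z_i)$ is a random walk, and $L_n(x)$ is the number of visits of $Y$ to $x$ during the first $n$ blocks. We write
$R:=R_0$, $\xi:=\xi_0$, and $\xi(B):=\sum_{z\in B}\xi(z)$. Let $H$ be the group generated by the step of $Z$, and
$G_Z(n):=\sum_{i<n}\Pb(Z_i=0)$.

\begin{lemma}\label{lem:green}
The subgroup $H$ has finite index, and $\kappa:=\E[\xi(x+H)]$ does not depend on $x$. The walk $Z$ is recurrent, and
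$G(n)\sim\kappa\,G_Z(n)$.
\end{lemma}

\begin{proof}
Let $H'\supset H$ be a subgroup of finite index. By the law of large numbers, $Y$ spends a fraction
$\E[\xi(x+H')]/\E[R]$ of its time in $x+H'$. By Birkhoff's theorem on $A\times\Z^2/H'$ and Hypothesis~\ref{hyp}(iii), this
fraction is $1/[\Z^2:H']$. Since $\xi(0)\geq1$, we get $[\Z^2:H']\leq\E[R]$. Thus $H$ has finite index, and taking $H'=H$
gives the first claim.

Let $\phi_n(x):=\sum_{k<n}\Pb(Y_k=x)$. We have
\begin{equation}\label{eq:phi}
\phi_n(x)\leq\E[L_n(x)]=\sum_{z\in H}\E[\xi(x-z)]\sum_{i<n}\Pb(Z_i=z)\leq\kappa\,G_Z(n).
\end{equation}
The letter $\omega_0$ belongs to the first block, and the later blocks are independent of the first one. Since
$\E[R^2]<\infty$, Hypothesis~\ref{hyp}(iii) gives
\begin{equation}\label{eq:stat}
G(n)=\frac1{\E[r(\omega_0)]}\,\E\Big[\sum_{j<r(\omega_0)}\phi_n(Y_j-Y_R)\Big]+O(1).
\end{equation}
As $G(n)\to\infty$, Equations~\eqref{eq:phi} and~\eqref{eq:stat} show that $Z$ is recurrent. It then hits every $z\in H$
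almost surely, so $\sum_{i<n}\Pb(Z_i=z)\sim G_Z(n)$. By dominated convergence, $\E[L_n(x)]\sim\kappa\,G_Z(n)$ for every $x$.

Let $n':=\lfloor n/(2\E[R])\rfloor$. Then $\phi_n(x)\geq\E[L_{n'}(x)]-\E[T_{n'}\one_{\{T_{n'}>n\}}]$, and the last term tends
to $0$ by Cram\'er's bound. By Theorem~\ref{thm:kernel}, $G_Z(n')\sim G_Z(n)$. Hence $\phi_n(x)\sim\kappa\,G_Z(n)$ for every
$x$. Dominated convergence in~\eqref{eq:stat} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ext}}

By Hypothesis~\ref{hyp}(iii), $S$ is obtained from a path $Y$ by a random time shift and a translation, and the law of this
path is absolutely continuous with respect to the one above. Almost surely, for large $n$, the number of visits of $Y$ to $x$
before time $n$ lies between $L_{n'}(x)$ and $L_n(x)$ for all $x$, where $n'=\lfloor n/(2\E[R])\rfloor$. In view of
Lemma~\ref{lem:green}, it is enough to prove that almost surely
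\begin{equation}\label{eq:goal}
\#\{x:\ L_n(x)\geq a\kappa\,G_Z(n)\log n\}=
\begin{cases}n^{1-a+o(1)}&\text{if }0<a<1,\\0\text{ for large }n&\text{if }a>1.\end{cases}
\end{equation}

\medskip
\noindent\textbf{Upper bound.}
We use Khas'minskii's argument~\cite{Kh}. Kill $Z$ at the time $\zeta$ of Section~\ref{sec:walk}, and let $g_n$ and $g$ refer
to $Z$. Put $L(x):=L_\zeta(x)$. Fix $\eps\in(0,1)$, and let $\lambda:=(1-\eps)/(\kappa g)$, which tends to $0$. We have
\[
e^{\lambda L(x)}-1=\sum_{i<\zeta}\big(e^{\lambda\xi_i(x-Z_i)}-1\big)
\exp\Big(\lambda\sum_{i<j<\zeta}\xi_j(x-Z_j)\Big).
\]
Let $\Phi$ be the supremum of $\E_z[e^{\lambda L(x)}]$ over $x\in\Z^2$ and $z\in H$. The Markov property and the inequality
$e^{\lambda\xi}-1\leq\lambda\xi e^{\lambda R}$ give
\begin{equation}\label{eq:khas}
\E_z\big[e^{\lambda L(x)}-1\big]\leq\Phi\,\lambda\sum_{y\in H}g_n(y-z)\,\E\big[\xi(x-y)e^{\lambda R}\big].
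\end{equation}
Since $g_n\leq g$ and $R$ has an exponential moment, the right-hand side is at most $(1-\eps/2)\Phi$ for large $n$. Applying
this first to finitely many blocks, so that the supremum is finite, we get $\Phi\leq2/\eps$ by monotone convergence.

Summing~\eqref{eq:khas} over $x$, with $z=0$, gives $\sum_x\E[e^{\lambda L(x)}-1]=O(n)$. By Markov's inequality, the expected
number of sites such that $L(x)\geq a\kappa g\log n$ is $O(n^{1-(1-\eps)a})$. As $\eps$ is arbitrary, Step 1 of
Subsection~\ref{subsec:proof} now yields the upper bounds in~\eqref{eq:goal}.

\medskip
\noindent\textbf{Lower bound.}
Let $\tau$ be the first return time of $Z$ to $0$, and let $W:=\sum_{i<\tau}\xi_i(-Z_i)$ be the number of visits of $Y$ to $0$
during this excursion. The walk $Z$ is recurrent and irreducible on $H$, and it preserves the counting measure. By Kac's
formula, an excursion visits each site of $H$ once on average. Block $i$ is independent of $Z_i$ and of $\{i<\tau\}$, so
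\[
\E[W]=\sum_{y\in H}\E[\xi(-y)]=\kappa.
\]
Fix $a\in(0,1)$ and $\eps>0$, and let $k:=\lceil aG_Z(n)\log n\rceil-1$. As $W\geq0$, a sum of $k$ independent copies of $W$ is
smaller than $(1-\eps)\kappa k$ with probability at most $e^{-c_\eps k}$, for some $c_\eps>0$.

For each $i<n$, apply this to the $k$ excursions of $Z$ from $Z_i$ which follow time $i$. The probability that the bound fails
for some $i<n$ is at most $ne^{-c_\eps k}$. This is summable in $n$, because $G_Z(n)\to\infty$. Hence, almost surely for large
$n$, every site $x$ which $Z$ visits more than $k$ times before time $n$ satisfies $L_n(x)\geq(1-\eps)\kappa k$. By
Theorem~\ref{thm:walk} applied to $Z$, there are $n^{1-a+o(1)}$ such sites. Since $a$ and $\eps$ are arbitrary, this gives the
lower bound in~\eqref{eq:goal}.\qed

\section{Application: Lorentz gases}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:lorentz}]
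Let $T$ be the collision map of the billiard on the torus $\R^2/\Z^2$, let $\mu$ be its normalized Liouville measure, and let $F$
be the change of cell. We check the assumptions of Theorem~\ref{thm:ext}.

The map $T$ is modelled by a Young tower with exponential tails. This is due to Young~\cite{Young} in finite horizon, and to
Chernov~\cite{Chernov} in infinite horizon. After taking the quotient by the stable leaves, the return map to the base is
Gibbs--Markov with full branches. The function $F$ is constant on stable leaves and on the elements of the partition of the tower
(see~\cite{SV1,SV2}). Let $\mathcal B$ be the set of branches, $m$ the absolutely continuous invariant probability of the return
map, $r$ the return time, and $w(b)$ the list of the values of $F$ along the branch $b$. Then Hypothesis~\ref{hyp} holds.

If $H$ has finite index, the extension to $A\times\Z^2/H$ is the collision map of a dispersing billiard on $\R^2/H$ with a
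connected table. It is ergodic by Sinai's theorem~\cite{Sinai}.

Finally, the local limit theorems of Sz\'asz and Varj\'u~\cite{SV1,SV2} state that
\[
\mu(S_n=0)\sim\frac1{2\pi\sqrt{\det\Sigma}}\times
\begin{cases}1/n&\text{in finite horizon,}\\1/(n\log n)&\text{in infinite horizon.}\end{cases}
\]
Hence $2\pi\sqrt{\det\Sigma}\,G(n)$ is equivalent to $\log n$ in the first case, and to $\log\log n$ in the second. In particular
$G(n)\to\infty$, and Theorem~\ref{thm:ext} applies.
\end{proof}

\end{document}
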